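\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thr}{\hspace*{-1.5mm}}[section]
\newenvironment{stm}[1]{\begin{thr}{\bf #1. }}{\end{thr}}
\newcommand{\pr}{\noindent{\bf Proof. }}
\newcommand{\ep}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Uniform limits of vacuum spacetimes that are not Einstein--Vlasov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Burnett's conjecture on high-frequency limits of vacuum spacetimes
does not extend to sequences whose first derivatives are merely bounded in
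$L^2$. In every dimension $n\ge 8$ we construct smooth Ricci-flat Lorentzian
metrics on a fixed domain that converge uniformly, and weakly in $H^1$, to an
analytic metric which does not solve the Einstein--massless Vlasov system for
any Vlasov field. In dimension four the same holds for solutions of Einstein's
equations with two complex massless scalar fields. We first construct a
stationary solution as a compactly bounded generalized map and then replace it
by a net of exact solutions.
\end{abstract}

\section{Introduction}

Gravitational waves of small amplitude and high frequency act on the background
geometry like matter (\cite{Isa}). Burnett \cite{Bur} conjectured that this
matter is always collisionless: if vacuum metrics converge uniformly and their
first derivatives stay bounded, then the limit should solve the
Einstein--massless Vlasov system. Under these hypotheses the effective
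stress-energy tensor is trace-free and satisfies the weak energy condition
(\cite{GW}). The Vlasov equation itself was derived, under further assumptions
on the sequence, in $U(1)$-symmetry (\cite{HL1,GT}) and, in all dimensions
$n\ge4$, in generalized wave coordinates (\cite{HL2}). We refer to \cite{HL3}
for a survey.

A pointwise bound on the first derivatives forbids the energy of the waves to
concentrate. Luk and Rodnianski \cite{LR} removed this restriction for
angularly regular spacetimes in double null gauge. In their class the metrics
converge uniformly and weakly in $H^1$, concentrations do occur, and the limit
nevertheless consists of null dust moving along geodesics (see also \cite{LL}
for torus symmetry). Huneau and Luk (\cite{HL3}, Sec.\ 8) ask whether the
conjecture has an analogue in lower regularity in general, and in particular
whether a suitable defect measure still obeys the Vlasov equation.

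In this paper we give a negative answer for uniform and weak $H^1$ convergence
in all dimensions $n\ge8$ (Theorem \ref{main}). The approximating metrics are
smooth and exactly Ricci-flat, and the limit is analytic. Its matter consists of
two null dusts whose flow lines are not geodesics, so that no measure, however
defined, can serve as its Vlasov field. In dimension four we obtain the same
result for the Einstein--scalar field system. The pure vacuum case in
dimensions $4\le n\le7$ is not decided here.

The mechanism goes back to Tolman, Ehrenfest and Podolsky \cite{TEP}, who found
that antiparallel beams of light attract each other, and to Wheeler's geons
\cite{Whe}. Two such beams can form a thin bound pair. We place a lattice of
pairs in a background field that pulls the two members of each pair in opposite
directions. The binding potential tends to zero uniformly, but it goes on
transferring momentum from one beam to the other.

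The nets we construct resemble Kunzinger's manifold-valued
generalized functions \cite{Kun}. There the values of a net of maps are confined to a
compact part of the target, while its derivatives may grow like any power of a
small parameter. Such a net is evaluated at points that move with the
parameter. In our case the target is a manifold of Lorentzian forms, the moving
points are the centres of the beams, and the values of the metric there
determine wave covectors of diverging length. We use the terminology rather than
the theorems of \cite{Kun}. Section \ref{sec2} reduces the field equations and
identifies the limit. In Section \ref{sec3} we construct a stationary net that
solves the equations up to exponentially small errors, and in Section
\ref{sec4} we pass to exact solutions. Other borrowed ingredients are the boson
star ansatz (\cite{Kau}), the reduction method for concentrating bound states
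(\cite{FW}), and the derivation of equations of motion from surface integrals
(\cite{EIH}).

We conclude the introduction with some terminology. Let $g$ be a smooth
Lorentzian metric on an open set $\Omega\subseteq\R^n$, and put
$p(x,\xi)=g^{-1}_x(\xi,\xi)$ and
$\{p,\Theta\}=\pa_\xi p\cdot\pa_x\Theta-\pa_xp\cdot\pa_\xi\Theta$. As in
\cite{HL2}, we say that $g$ \emph{solves the Einstein--massless Vlasov system}
if there is a nonnegative Radon measure $\mu$ on $\Omega\times S^{n-1}$,
supported in $\{p=0\}$, such that
\begin{equation}\label{EV}
\int\Ric(Y,Y)\,d\mathrm{vol}_g=\int\xi(Y)^2\,d\mu,\qquad
\int\{p,\Theta\}\,d\mu=0 .
\end{equation}
Here $Y$ is any test vector field, and $\Theta$ is any smooth function on
$\Omega\times(\R^n\setminus0)$ that is positively homogeneous of degree one in
$\xi$ and compactly supported in $x$. Classical solutions are included.

Our nets are indexed by small $\eps>0$, and we set
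\begin{equation}\label{scales}
\Lambda=\eps^{-3/2},\qquad D=\eps^2\Lambda=\eps^{1/2},\qquad
R=\eps e^{-\Lambda}.
\end{equation}
The role of the regularization parameter of \cite{Kun} is played by $R$. Thus a
net of smooth maps is \emph{c-bounded} if it sends each compact set into a fixed
compact set, and \emph{moderate} if each derivative is locally $O(R^{-N})$ for
some $N$. We call a net of functions \emph{exponentially negligible} if each
derivative, including the one of order zero, is locally
$O(\exp(-c\,\eps^{1/4}/R))$ for some $c>0$. For a moderate net it suffices to
have this bound for the local $L^2$ norms, by the Gagliardo--Nirenberg
inequalities. This is the analogue of \cite{GFKS}, Th.\ 13.1.

\section{Stationary metrics and pairs of beams}\label{sec2}

A wave with a single smooth phase on an open set cannot serve our purpose,
since the phase solves the eikonal equation in the limit and its rays are
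geodesics. We therefore use many separate beams, each with its own constant
covector.

Let $(t,z,x_1,x_2)$ be coordinates on $\R^4$ and $s^\pm=(t\mp z)/\sqrt2$. The
symbols $\nabla$, $\Delta$ and the indices $1,2$ refer to $x=(x_1,x_2)$. Let
$u=(a_+,a_-,W,\Psi)$ be a function of $x$ with values in the manifold
$\{a_+a_-<1,\ W>0\}$. Put
\[
m=1-a_+a_-,\quad \omega=W^{-1/2}e^{2\Psi},\quad
\theta^\pm=ds^\pm+a_\pm ds^\mp,\quad X_\pm=\pa_{s^\mp}-a_\pm\pa_{s^\pm},
\]
\[
g[u]=-\frac Wm(\theta^+\otimes\theta^-+\theta^-\otimes\theta^+)
+\omega\,(dx_1^2+dx_2^2).
\]
The vectors $X_\pm$ are null, $\theta^\pm(X_\pm)=0$ and
$\theta^\pm(X_\mp)=m$. The value $u_\circ=(0,0,1,0)$ gives the Minkowski metric.

Let $G$ be the $(s^+,s^-)$-block of $g[u]$, so that $\det G=-W^2$, and let
$J_i=G^{-1}\pa_iG$. By the standard formulae for two commuting Killing fields,
the mixed components of the Ricci tensor vanish, and
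\[
\Ric^A{}_B=-\frac{\pa_i(WJ_i)^A{}_B}{2W\omega},\qquad
\Ric_{ij}=\Ric^\omega_{ij}-\mathrm{Hess}^\omega_{ij}\log W
-\tfrac14\mathrm{tr}(J_iJ_j),
\]
where the superscript refers to the metric $\omega\,dx^2$. Since
$(\pa_iG)(X_\pm,X_\pm)=-2W\pa_ia_\pm$, this gives
\begin{equation}\label{ric}
\begin{aligned}
\frac\omega W\,\Ric(X_\pm,X_\pm)&=\Delta a_\pm+\frac{\nabla W\cdot\nabla a_\pm}W
+\frac{2a_\mp}m|\nabla a_\pm|^2,\\
\frac{2\omega}m\,\Ric(X_+,X_-)&=\Delta W,\\
\Ric_{11}+\Ric_{22}&=-2\Delta\Psi-\frac{\Delta W}{2W}
-\frac{2\nabla a_+\cdot\nabla a_-}{m^2}.
\end{aligned}
\end{equation}
Moreover, $W\Ric_{ij}$ has the same trace-free part as
\begin{equation}\label{tf}
-\pa_i\pa_jW+\pa_i\Psi\pa_jW+\pa_j\Psi\pa_iW
-\frac W{m^2}(\pa_ia_+\pa_ja_-+\pa_ja_+\pa_ia_-).
\end{equation}

The Einstein equations for a pair $\phi=(\phi_+,\phi_-)$ of complex massless
scalar fields are
\begin{equation}\label{ES}
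\Ric[g]=S[\phi]:=\sum_\pm\mathrm{Re}\,(d\phi_\pm\otimes d\bar\phi_\pm),\qquad
\Box_g\phi_\pm=0.
\end{equation}
We take each $\phi_\pm$ to be a locally finite sum of \emph{beams}
$f(x)e^{i\kappa\cdot s}$ with disjoint supports. Here $f$ is real and $\kappa$
is a constant combination of $ds^+$ and $ds^-$. Summing over the beams of both
fields, we have $S[\phi]=\sum(df\otimes df+f^2\kappa\otimes\kappa)$. For each
beam set
\[
V=g^{-1}(\kappa,\kappa)=-\frac{2\kappa(X_+)\kappa(X_-)}{Wm},\qquad
\cE_f=\nabla\cdot(W\nabla f)-W\omega Vf ,
\]
so that $\Box_g(fe^{i\kappa\cdot s})=(W\omega)^{-1}\cE_fe^{i\kappa\cdot s}$.
The Einstein equations for the components in (\ref{ric}) form the elliptic
system
\begin{equation}\label{ell}
\Delta u=\cB(u,\nabla u)+\cS .
\end{equation}
The components of $\cB$ and $\cS$ are
\begin{align*}
\cB_\pm&=-\frac{\nabla W\cdot\nabla a_\pm}W-\frac{2a_\mp}m|\nabla a_\pm|^2,
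&\cS_\pm&=\frac\omega W\sum f^2\kappa(X_\pm)^2,\\
\cB_W&=0,&\cS_W&=-W\omega\sum f^2V,\\
\cB_\Psi&=-\frac{\nabla a_+\cdot\nabla a_-}{m^2},
&\cS_\Psi&=\sum\Big(\tfrac14\omega f^2V-\tfrac12|\nabla f|^2\Big).
\end{align*}

\begin{stm}{Lemma}\label{bianchi}
Suppose that (\ref{ell}) holds and let $E=\Ric[g[u]]-S[\phi]$. Then the only
nonzero components of $E$ are $E_{11}=-E_{22}$ and $E_{12}=E_{21}$, and
\begin{equation}\label{div}
\pa_i(WE_{ij})=-\sum\cE_f\,\pa_jf .
\end{equation}
If $\{t=0\}$ is spacelike, the constraint equations of (\ref{ES}) hold on it.
Off the supports of the beams,
\begin{equation}\label{Eij}
\begin{aligned}
WE_{11}&=\pa_2^2W+\pa_1\Psi\pa_1W-\pa_2\Psi\pa_2W
-\frac W{m^2}(\pa_1a_+\pa_1a_--\pa_2a_+\pa_2a_-),\\
WE_{12}&=-\pa_1\pa_2W+\pa_1\Psi\pa_2W+\pa_2\Psi\pa_1W
-\frac W{m^2}(\pa_1a_+\pa_2a_-+\pa_2a_+\pa_1a_-).
\end{aligned}
\end{equation}
\end{stm}
\pr The first claim restates (\ref{ell}). In particular $E$ is trace-free, so
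the contracted Bianchi identity gives
$\mathrm{div}_gE=-\sum_\pm\mathrm{Re}(\Box_g\phi_\pm\,d\bar\phi_\pm)$, which is
(\ref{div}). The normal of $\{t=0\}$ lies in the span of $X_\pm$ and is
therefore annihilated by $E$. This gives the constraints. Finally, (\ref{Eij})
follows from (\ref{tf}) because $\Delta W=0$ off the beams. \ep

For functions of $x_1$ alone define
\[
\cH(u,u')=\Psi'W'-Wa_+'a_-'/m^2 .
\]
Direct differentiation shows that
\begin{equation}\label{Hder}
u''=\cB(u,u')+(\rho_+,\rho_-,0,0)\quad\Longrightarrow\quad
\cH(u,u')'=-\frac W{m^2}(\rho_+a_-'+\rho_-a_+').
\end{equation}
We can now describe the metrics that will occur as limits.

\begin{stm}{Proposition}\label{limit}
Let $u_0=(a_+,a_-,W,\Psi)$ be a function of $x_1$ on an interval, with
$a_+'>0>a_-'$ and
\begin{equation}\label{ode}
u_0''=\cB(u_0,u_0')+(\rho_+,\rho_-,0,0),\quad
\rho_\pm=\frac{\pm2a_\pm'}{a_+'-a_-'},\quad \cH(u_0,u_0')=0 .
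\end{equation}
Then $g[u_0]$ is analytic and
\begin{equation}\label{dust}
\Ric[g[u_0]]=\frac W{\omega m^2}
(\rho_-\,\theta^+\otimes\theta^++\rho_+\,\theta^-\otimes\theta^-).
\end{equation}
Neither $g[u_0]$ nor its product with a Euclidean space solves the
Einstein--massless Vlasov system on any nonempty open set.
\end{stm}
\pr The differential equation is analytic, and (\ref{dust}) follows from
(\ref{ric}) and (\ref{tf}). Suppose that $\mu$ satisfies (\ref{EV}). Taking for
$Y$ multiples of $\pa_1$, $\pa_2$ and the Euclidean coordinate fields, we see
that $\mu$ is supported on covectors in the span of $ds^\pm$. Being null, these
are multiples of $\theta^+$ or $\theta^-$. Taking multiples of $X_-$, we see
that the first kind carries positive mass over every open set.

Let $\beta\ge0$ be a nonzero test function and put
\[
\Theta=\beta\,\xi_1\,\xi(X_-)^2/|\xi|^2,\qquad \xi_1=\xi(\pa_1).
\]
On the support of $\mu$ we have $\xi_1=0$, hence
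$\{p,\Theta\}=-\beta\,\pa_1p\;\xi(X_-)^2/|\xi|^2$. This vanishes on multiples
of $\theta^-$. At $\xi=c\,\theta^+$ we have $\pa_1p=2c^2a_+'/W>0$. Thus
$\int\{p,\Theta\}\,d\mu<0$, a contradiction. \ep

The transverse profile of a bound pair is governed by the logarithmic Choquard
equation. For $y\in\R^2$ write
\[
\ell(y)=\log(2+|y|),\qquad U[\rho]=\frac1{2\pi}\log|\cdot|*\rho .
\]
We use the following result (\cite{CW} for existence, \cite{BCV} for
nondegeneracy). The equation $-\Delta Q+Q+U[Q^2]Q=0$ has a positive radial
solution in $\{q\in H^1(\R^2):\int\ell q^2<\infty\}$. In this space the kernel
of the linearization
\[
\cL q=-\Delta q+q+U[Q^2]q+2QU[Qq]
\]
is spanned by $\pa_1Q$ and $\pa_2Q$. Since the potential $U[Q^2]$ tends to
infinity, $Q$ and its derivatives decay faster than any exponential.

Let $M=\int Q^2$. The function $r^2Q(ry)$ solves the same equation with the
coefficient $1$ replaced by $r^2(1+\frac M{2\pi}\log r)$. Differentiating at
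$r=1$, we find that $\dot Q=2Q+y\cdot\nabla Q$ satisfies
$\cL\dot Q=-(2+\frac M{2\pi})Q$ and $\int Q\dot Q=M$. Consequently
\begin{equation}\label{nondeg}
\cL q\in\R Q\ \mbox{ and }\ \textstyle\int Qq=0\quad\Longrightarrow\quad
q\in\mathrm{span}(\pa_1Q,\pa_2Q).
\end{equation}
This property is invariant under the scaling. From now on we rescale $Q$ so
that $\int Q^2=1$. Then $\cL_0Q=0$ and $\cL=\cL_0+2QU[Q\,\cdot]$, where
\[
\cL_0=-\Delta+U[Q^2]-e_0
\]
for some $e_0\in\R$. The operator $\cL_0$ is nonnegative, since $Q>0$, and has
compact resolvent.

Let $\cX$ and $\cY$ be the spaces of $C^1$, respectively continuous, functions
on $\R^2$ that are even in $y_2$ and have finite norms
\[
\|q\|_\cX=\sup e^{|y|}(\ell|q|+|\nabla q|),\qquad
\|b\|_\cY=\sup e^{|y|}|b| .
\]

\begin{stm}{Lemma}\label{lin}
For $b_\pm\in\cY$ there are unique $q_\pm\in\cX$ and $\eta_\pm,\nu\in\R$ with
\begin{equation}\label{linsys}
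\begin{gathered}
\cL_0q_\pm+2QU[Qq_\mp]-\eta_\pm Q-\nu\,\pa_1Q=b_\pm,\\
\textstyle\int Qq_\pm=0,\qquad\int(q_++q_-)\pa_1Q=0 .
\end{gathered}
\end{equation}
Their norms are bounded by $C(\|b_+\|_\cY+\|b_-\|_\cY)$.
\end{stm}
\pr We first work in the domain of $\cL_0$ in the even part of $L^2$. The
operator $QU[Q\,\cdot]$ is Hilbert--Schmidt, so (\ref{linsys}) is a Fredholm
problem of index zero. Let $b_\pm=0$. Adding the two equations gives
\[
\cL(q_++q_-)=(\eta_++\eta_-)Q+2\nu\,\pa_1Q .
\]
Pairing with $\pa_1Q$ yields $\nu=0$. Then (\ref{nondeg}), evenness and the
last constraint give $q_++q_-=0$. The difference $q=q_+-q_-$ satisfies
$\cL_0q-2QU[Qq]\in\R Q$. Pairing with $q$ and using $\int Qq=0$, we get
\[
\langle\cL_0q,q\rangle+2\|\nabla U[Qq]\|_{L^2}^2=0 .
\]
So $q=0$, and then $\eta_\pm=0$. Hence the problem is uniquely solvable, with
$L^2$ bounds.

The equations now bound $\cL_0q_\pm$ in $\cY$, and local elliptic estimates
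bound $q_\pm$ on compact sets. Outside a large disc the potential of $\cL_0$ is
positive and $\cL_0(e^{-|y|}/\ell)\ge c\,e^{-|y|}$. The maximum principle
therefore bounds $\ell q_\pm$ in $\cY$. Thus $\Delta q_\pm$ is bounded in $\cY$,
and the interior gradient estimate completes the proof. \ep

\section{A stationary generalized solution}\label{sec3}

We place pairs of beams of width $R$ and energy of order $\eps^2$ on a square
lattice of mesh $\eps$. Each pair produces a logarithmic potential well of
depth about $D$. The choice of $\Lambda$ in (\ref{scales}) reconciles two
requirements. Uniform convergence needs $D\to0$, that is
$\Lambda\ll\eps^{-2}$. On the other hand, the beams have to be cut off before
they meet their neighbours. This causes errors of size
$\exp(-c\Lambda^{1/2}\eps/R)$, which the evolution will amplify by
$\exp(C\eps^{1/3}/R)$. So we also need $\Lambda\gg\eps^{-4/3}$.

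A small constant $L$ and a large constant $C_0$ will be fixed in Lemma
\ref{metric}. Until then, $C$ denotes constants independent of $L$, $C_0$ and
$\eps$, whereas $O(\cdot)$ may depend on $L$ and $C_0$. We always assume $\eps$
to be sufficiently small.

We work on the cylinder $Z=[-2L,2L]\times\R/\eps\mathbb Z$. For a function $u$
on $Z$ let $\bar u(x_1)$ be its mean over $x_2$, and let $\tilde u=u-\bar u$.
For $j\in\mathbb Z$ with $|j|\eps\le L$ define the centre $c_j=(j\eps,0)$ and
the cell $K_j=\{|x_1-j\eps|\le\eps/2\}$. On $K_j$ we take $|x_2|\le\eps/2$ and
use the variable $y=(x-c_j)/R$. There
\begin{equation}\label{ell-bounds}
\ell(y)\le C\Lambda,\qquad R|y|\le C\eps^2D\,\ell(y).
\end{equation}
The second inequality holds because $r/\log(2+r)$ is increasing and
$\eps/\Lambda=\eps^2D$. Let $\chi$ be a fixed smooth cut-off function of
$|x-c_j|/\eps$, equal to $1$ for $|x-c_j|\le\eps/8$ and supported in
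$|x-c_j|<\eps/4$. Finally put
\[
\delta(x)=\min\big(\eps,\,R+\min_j\mathrm{dist}(x,c_j)\big),\qquad
v_\circ=(1,-1,1,-1).
\]
Vectors in $\R^4$ are measured in the maximum norm. The index $j$ is usually
suppressed.

\begin{stm}{Definition}\label{conf}
A configuration consists of a map $u\in C^1(Z,\R^4)$, even in $x_2$, with
\begin{equation}\label{uset}
\bar u(-2L)=u_\circ,\qquad|\bar u'-v_\circ|\le\tfrac1{10},\qquad
|\nabla\tilde u|\le C_0\eps^2/\delta ,
\end{equation}
together with, for each cell, a number $\tau\in[-\frac12,\frac12]$, profiles
$F_\pm=Q+q_\pm$ and numbers $e_\pm=e_0+\eta_\pm$, where
$\|q_\pm\|_\cX\le D^{1/2}$ and $|\eta_\pm|\le D^{1/2}$.
\end{stm}

Integrating (\ref{uset}) and using (\ref{ell-bounds}), we obtain
\begin{equation}\label{osc}
\tilde u=O(D),\qquad|u-u_\circ|\le5L,\qquad
u-u(c_j)=O(\eps^2\ell)=O(D)\ \mbox{ on }K_j .
\end{equation}
In particular the maps $u$ are c-bounded, although their gradients may be of
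order $\eps^2/R$.

A configuration determines two beams in each cell, one for $\phi_+$ and one for
$\phi_-$. They are defined through the values of $u$ at the centre. With
$\rho_\pm=1\pm\tau$ let
\begin{equation}\label{beams}
\begin{gathered}
f_\pm=A\chi F_\pm(y),\qquad\kappa_\pm=k_\pm(ds^\pm+\alpha_\pm ds^\mp),\\
A^2=\frac{2\eps^4\rho_+\rho_-}{m(c_j)^2},\qquad
k_\pm^{-2}=2\eps^2R^2\rho_\pm\,\frac\omega W(c_j),\\
\alpha_\pm=a_\pm(c_j)+\eps^2\rho_\pm\big(e_\pm-U[F_\mp^2](0)\big),
\end{gathered}
\end{equation}
where $A,k_\pm>0$. We have $\kappa_\pm(X_\pm)=k_\pm(\alpha_\pm-a_\pm)$ and
$\kappa_\pm(X_\mp)=k_\pm(1-\alpha_\pm a_\mp)$. Hence (\ref{osc}) gives, on
$K_j$,
\begin{equation}\label{V}
R^2\omega V_\pm=(1+O(D))\,\frac{a_\pm-\alpha_\pm}{\eps^2\rho_\pm}=O(\ell),
\end{equation}
\begin{equation}\label{source}
\cS=\frac{\eps^2}{R^2}\Big((\rho_+F_-^2,\ \rho_-F_+^2,\ 0,\ 0)
+O(De^{-|y|})\Big).
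\end{equation}
Outside the cells $\cS=0$. Thus each beam produces the potential felt by the
other one.

Given a configuration, we define $u^*=(a_+^*,a_-^*,W^*,\Psi^*)$ as the solution
of the linear equation $\Delta u^*=\cB(u,\nabla u)+\cS$ under the following
conditions. On each of the two boundary circles of $Z$, the functions
\[
a_+^*,\quad a_-^*,\quad W^*,\quad\Psi^*-\log\pa_1W^*
\]
are constant. At $x_1=-2L$ the mean of $u^*$ has the value $u_\circ$ and the
derivative $v_\circ+(0,0,0,\sigma)$, where $\sigma$ is the mean of
\[
\pa_1\tilde a_+\pa_1\tilde a_--\pa_1\tilde\Psi\pa_1\tilde W
\]
over that circle. So the mean of $u^*$ solves an initial value problem and the
remainder solves a Dirichlet problem, $W^*$ being computed before $\Psi^*$.
These conditions are designed to control the components $E_{ij}$, which are not
covered by (\ref{ell}).

\begin{stm}{Lemma}\label{metric}
One can fix $L$ and $C_0$ so that $u^*$ is well defined and satisfies
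(\ref{uset}). Moreover, on the support of $\chi$ in $K_j$,
\begin{equation}\label{well}
a_\pm^*(x)-a_\pm^*(c_j)=\eps^2\rho_\pm
\Big(U[F_\mp^2](y)-U[F_\mp^2](0)+O(D\ell)\Big).
\end{equation}
\end{stm}
\pr We have $|\cB|\le C+O(\eps^4\delta^{-2})$, and
$|\cS|\le C\eps^2R^{-2}e^{-|y|}$ on each cell. The integral of $\delta^{-2}$
over a slab of width $\eps$ is at most $C\Lambda$. Hence the integral of
$|\cB|+|\cS|$ over such a slab is at most $C\eps^2$. Since $\sigma=O(\eps^2)$,
the derivative of the mean of $u^*$ differs from $v_\circ$ by at most
$CL+O(\eps^2)$. We fix $L$ so that this is less than $\frac1{10}$, and so that
$|u-u_\circ|\le5L$ keeps $g[u]$ close to the Minkowski metric, with all light
speeds less than $2$.

On the infinite cylinder, the Green function for the part with mean zero is
\[
\Gamma(x)=\frac1{2\pi}\log\big|1-e^{-2\pi(|x_1|+ix_2)/\eps}\big| .
\]
The Dirichlet Green function of $Z$ is obtained from it by odd reflections. We
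have $|\nabla\Gamma|\le C\mathcal G$ with
$\mathcal G(x)=e^{-|x_1|/\eps}/|x|$, where $|x|$ is the distance from $0$ on
the cylinder. Splitting the integrals at distance $\delta(x)/2$ from $x$ and
from the nearest centre gives
\begin{equation}\label{conv}
\mathcal G*1\le C\eps,\qquad
\mathcal G*\delta^{-2}\le\frac{C\Lambda}\delta,\qquad
\mathcal G*\sum_j1_{K_j}\frac{e^{-|y|}}{R^2}\le\frac C\delta .
\end{equation}
For zero Dirichlet data, the gradient of the part with mean zero is therefore
bounded by
\[
C\eps+O(\eps^2D/\delta)+C\eps^2/\delta\le C\eps^2/\delta .
\]
The source of $W^*$ is supported in $|x_1|\le L+\eps$. So near $\pa Z$ the part
of $W^*$ with mean zero is $O(e^{-L/(2\eps)})$, together with its derivatives.
Thus $\pa_1W^*>\frac12$ on $\pa Z$, and the boundary data for $\Psi^*$ make an
equally small contribution. We obtain (\ref{uset}) by taking $C_0$ large.

To prove (\ref{well}), let $|x-c_j|\le\eps/4$. For sources in $K_j$ the
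gradient of the Green function differs from that of $\frac1{2\pi}\log|\cdot|$
by $O(1/\eps)$. The sources in all other cells together contribute $O(\eps)$ to
$\nabla u^*(x)$, and the mean contributes $O(1)$. By (\ref{source}) and
(\ref{conv}),
\[
\nabla a_\pm^*=\eps^2\rho_\pm\nabla_x\big(U[F_\mp^2](y)\big)
+O(1+\eps^2D/\delta).
\]
Integration from $c_j$ to $x$ yields an error $O(R|y|+\eps^2D\ell)$. By
(\ref{ell-bounds}) this is $O(\eps^2D\ell)$. \ep

Next we update the profiles. Evaluate (\ref{beams}) with $u^*$ in place of $u$,
keeping $F_\pm$, $e_\pm$ and $\tau$, and mark the resulting quantities with an
asterisk. Put
\[
p_\pm=U[F_\mp^2]-e_\pm-R^2\omega^*V_\pm^*,\qquad
P_\pm=\chi\big(p_\pm F_\pm+\nabla_y\log W^*\cdot\nabla_yF_\pm\big).
\]
By (\ref{V}) and (\ref{well}), $p_\pm=O(D\ell)$ on the support of $\chi$. Also
$\nabla_yW^*=O(\eps^2)$. Hence $\|P_\pm\|_\cY=O(D)$.

\begin{stm}{Lemma}\label{fixed}
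There is a configuration with $u^*=u$ such that, for each cell and some
$\nu=O(D)$,
\begin{equation}\label{inner}
-\Delta_yF_\pm+(U[F_\mp^2]-e_\pm)F_\pm=P_\pm+\nu\,\pa_1Q\quad\mbox{on }\R^2 .
\end{equation}
Here $\nu=0$ if $|\tau|<\frac12$, $\nu\le0$ if $\tau=\frac12$, and $\nu\ge0$ if
$\tau=-\frac12$.
\end{stm}
\pr The left hand side of (\ref{inner}) equals
$\cL_0q_\pm+2QU[Qq_\mp]-\eta_\pm Q+N_\pm$, where
\[
N_\pm=U[q_\mp^2]Q+\big(2U[Qq_\mp]+U[q_\mp^2]-\eta_\pm\big)q_\pm .
\]
By Definition \ref{conf}, $\|N_\pm\|_\cY=O(D)$. Let
$(q_\pm^*,\eta_\pm^*,\nu)$ be the solution of (\ref{linsys}) with
$b_\pm=P_\pm-N_\pm$. Its norm is $O(D)$, hence less than $D^{1/2}$. Let $\tau^*$
be the point of $[-\frac12,\frac12]$ nearest to $\tau-\nu$. Together with Lemma
\ref{metric}, this defines a map of the set of configurations into itself.

For fixed $\eps$ this set is closed and convex in the topology of uniform
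convergence of $u$, $q_\pm$, their first derivatives, and the parameters. The
functions $u^*$ and $q_\pm^*$ have uniformly bounded Laplacians, the boundary
data of $u^*$ are bounded in $C^3$, and $q_\pm^*$, $\nabla q_\pm^*$ decay
uniformly. So the image is relatively compact. If configurations converge, then
the boundary data converge, and the right hand sides of the linear problems
converge in $L^2$ by dominated convergence. Together with compactness this
proves continuity. Schauder's theorem provides a fixed point, and $\tau^*=\tau$
gives the stated signs. \ep

We fix such a configuration for each $\eps$. By elliptic regularity $u$ and
$F_\pm$ are smooth. Since (\ref{ell}) holds, Lemma \ref{bianchi} applies. Where
$\chi=1$, equation (\ref{inner}) says that
\begin{equation}\label{Ef}
\cE_{f_\pm}=-AWR^{-2}\,\nu\,\pa_1Q(y).
\end{equation}
The number $\nu$ measures the total force on the pair. The force of either beam
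on the other involves the large gradient $\eps^2/R$, so we avoid computing it
directly and use the flux through the boundary of the cell.

\begin{stm}{Lemma}\label{force}
In every cell $\nu=0$. Moreover, with $\bar u$ and $\bar u'$ evaluated at
$j\eps$,
\begin{equation}\label{rho}
\rho_\pm=\frac{\pm2\bar a_\pm'}{\bar a_+'-\bar a_-'}+O(D^{1/2}).
\end{equation}
\end{stm}
\pr Let $[\,\cdot\,]$ denote the value at $x_1=j\eps+\eps/2$ minus the value at
$x_1=j\eps-\eps/2$. We compute $[\overline{WE_{11}}]$ in two ways.

First we integrate (\ref{div}) over $K_j$ and use (\ref{Ef}). On the set where
$\chi\ne1$ we have $|y|\ge e^\Lambda/8$, so its contribution is $O(R^N)$ for
every $N$. Therefore
\begin{equation}\label{flux1}
\eps\,[\overline{WE_{11}}]=\frac{\nu A^2}R
\Big(2W(c_j)\|\pa_1Q\|_{L^2}^2+o(1)\Big)+O(R^N).
\end{equation}

Second, on the two edges of $K_j$ we have $\nabla\tilde u=O(\eps)$ and
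$\tilde u=O(\eps^2)$. When we average (\ref{Eij}) over an edge, $\pa_2^2W$ and
the terms linear in $\tilde u$ drop out. Hence
\begin{equation}\label{edge}
\overline{WE_{11}}=\cH(\bar u,\bar u')+O(\eps^2)
\end{equation}
on the edges. Within $K_j$ the functions $\bar u$ and $\bar u'$ vary by
$O(\eps)$. Moreover
\[
\int_{K_j}|\nabla\tilde u|^2=O(\eps^2D),\qquad\int F_\pm^2=1+O(D^{1/2}).
\]
Integrating (\ref{ell}) over $K_j$ and using (\ref{osc}) and (\ref{source}), we
get
\begin{equation}\label{step}
[\bar u']=\eps\Big(\cB(\bar u,\bar u')+(\rho_+,\rho_-,0,0)+O(D^{1/2})\Big).
\end{equation}
Also $[\bar u]=\eps\bar u'+O(\eps^2)$. Taylor's formula, (\ref{edge}) and
(\ref{Hder}) now give
\begin{equation}\label{flux2}
[\overline{WE_{11}}]=\frac{\eps\,\bar W}{(1-\bar a_+\bar a_-)^2}
\Big(\tau(\bar a_+'-\bar a_-')-(\bar a_+'+\bar a_-')\Big)+O(\eps D^{1/2}).
\end{equation}

By (\ref{uset}) we have $\bar a_+'-\bar a_-'\ge\frac95$ and
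$|\bar a_+'+\bar a_-'|\le\frac15$. If $\tau=\frac12$, then (\ref{flux2}) is at
least $c\eps$ with $c>0$. So $\nu>0$ by (\ref{flux1}), contradicting Lemma
\ref{fixed}. The case $\tau=-\frac12$ is excluded in the same way. Thus
$|\tau|<\frac12$ and $\nu=0$. Comparing (\ref{flux1}) with (\ref{flux2}) once
more, we obtain (\ref{rho}). \ep

We extend $u=u_\eps$ and the fields $\phi=\phi_\eps$ periodically in $x_2$ and
put $g_\eps=g[u_\eps]$. The next result says in particular that
$(g_\eps,\phi_\eps)$ represents a generalized solution of (\ref{ES}).

\begin{stm}{Proposition}\label{approx}
On $\{|x_1|<L\}\subseteq\R^4$ the following statements hold.
\begin{itemize}
\item[(i)] $|u_\eps-u_\circ|\le5L$, and
\[
\pa^ku_\eps=O(\eps^2R^{-k})\quad(k\ge1),\qquad
\pa^k\phi_\eps=O(\eps^2(\eps R)^{-k})\quad(k\ge0).
\]
\item[(ii)] The nets $E=\Ric[g_\eps]-S[\phi_\eps]$ and
$\Box_{g_\eps}\phi_\eps$ are exponentially negligible. The constraint equations
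hold exactly on $\{t=0\}$.
\item[(iii)] The nets $u_\eps$ and $\phi_\eps$ are bounded in $H^1$ on bounded
sets. Along a sequence $\eps\to0$, $u_\eps$ converges uniformly to a function
$u_0$ as in Proposition \ref{limit}.
\end{itemize}
\end{stm}
\pr (i) In the variable $y$, the function $u/\eps^2$ has bounded gradient.
Equations (\ref{ell}) and (\ref{inner}), the first multiplied by $R^2/\eps^2$,
form an elliptic system for $u/\eps^2$ and $F_\pm$ with principal part
$\Delta_y$. Its only unbounded coefficients are the potentials, which are
$O(\ell)$ and are always multiplied by a profile $F_\pm$. Iterating interior
estimates on unit discs gives
\[
\nabla_y^ku=O(\eps^2)\quad(k\ge1),\qquad
\nabla_y^kF_\pm=O(e^{-|y|/2})\quad(k\ge0)
\]
for $|x_1|\le3L/2$. Since $A=O(\eps^2)$ and $k_\pm=O((\eps R)^{-1})$, the claim
follows.

(ii) The constraints hold by Lemma \ref{bianchi}. As $\nu=0$, each $F=F_\pm$
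solves an equation
\[
-\Delta_yF-\chi\nabla_y\log W\cdot\nabla_yF+\mathcal VF=0,\qquad
\mathcal V=U[F_\mp^2]-e_\pm-\chi p_\pm .
\]
We have $\mathcal V\ge(\frac1{2\pi}-o(1))\ell-C$. So $\mathcal V\ge\Lambda/20$
for $|y|\ge e^\Lambda/100$. The drift coefficient is $O(\eps^2)$. Hence
\[
\exp\big(-\tfrac15\Lambda^{1/2}(|y|-e^\Lambda/100)\big)
\]
is a supersolution in that region. Now $\Lambda^{1/2}e^\Lambda=\eps^{1/4}/R$.
By the maximum principle and interior estimates, $F$ and $\nabla F$ are
$O(\exp(-c\,\eps^{1/4}/R))$ on the part of the cell where $\chi\ne1$. Where
$\chi=1$ we have $\cE_f=0$ by (\ref{Ef}). Thus $\cE_f$ is uniformly
$O(\exp(-c\,\eps^{1/4}/R))$, with a smaller $c>0$.

Next consider $w_1=WE_{11}$ and $w_2=WE_{12}$. On $\pa Z$, (\ref{Eij}) and the
boundary conditions give
\[
w_2=\pa_1W\,\pa_2(\Psi-\log\pa_1W)=0 .
\]
On the circle $x_1=-2L$ we have $W=m=1$, and the choice of $\sigma$ gives
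$\bar w_1=0$. The two components of the left hand side of (\ref{div}) are
$\pa_1w_1+\pa_2w_2$ and $\pa_1w_2-\pa_2w_1$. Since $w_2=0$ on $\pa Z$,
integration by parts shows that
\[
\int_Z|\nabla w_1|^2+|\nabla w_2|^2
=\int_Z(\pa_1w_1+\pa_2w_2)^2+(\pa_1w_2-\pa_2w_1)^2 .
\]
By Poincar\'e's inequality,
$\|E\|_{L^2(Z)}=O(\exp(-c\,\eps^{1/4}/R))$. The proof of (i) shows that $E$ and
$\cE_f$ are moderate on $\{|x_1|<3L/2\}$, so interpolation gives the claim.

(iii) A bounded set meets $O(\eps^{-2})$ periodic copies of the cells. Each of
them contributes $O(\eps^2)$ to $\int|\nabla u|^2\,dx$, and
$O(A^2(k_\pm^2R^2+1))=O(\eps^2)$ to $\int|\pa\phi|^2\,dx$. This gives the
$H^1$ bounds.

We have $\tilde u\to0$ uniformly, and
$\bar u'(r)-\bar u'(r')=O(|r-r'|+\eps)$. So along a sequence $\bar u$ converges
in $C^1$ to some $u_0$ with $|u_0'-v_\circ|\le\frac1{10}$. Summing (\ref{step})
over consecutive cells and using (\ref{rho}), we obtain the differential
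equation in (\ref{ode}) on $(-L,L)$. Finally, $\cH(u_0,u_0')=0$ follows from
(\ref{edge}) and (ii). \ep

\section{Exact solutions and their limit}\label{sec4}

It remains to remove the errors in Proposition \ref{approx} (ii). We do so by
solving the Cauchy problem with the data of $(g_\eps,\phi_\eps)$. No stability
of the bound pairs is needed, because the errors are smaller than the
reciprocal of the growth factor allowed by Gronwall's inequality. To make this
factor small enough we give different weights to the metric and to the scalar
fields.

Let $B_r\subseteq\R^3$ be the ball of radius $r$ about $0$ in the variables
$(z,x)$. Put $T=L/16$ and $\Omega_4=(-T,T)\times B_{L/8}$.

\begin{stm}{Proposition}\label{exact}
For small $\eps$ there is a smooth solution $(\hat g_\eps,\hat\phi_\eps)$ of
(\ref{ES}) on $\Omega_4$ such that $\hat g_\eps-g_\eps$ and
$\hat\phi_\eps-\phi_\eps$ tend to zero in $C^1(\Omega_4)$ faster than any power
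of $R$.
\end{stm}
\pr We drop the index $\eps$ and write $\hat g=g+h$, $\hat\phi=\phi+\zeta$. Let
$\Xi^\alpha=\hat g^{\mu\nu}(\hat\Gamma^\alpha_{\mu\nu}-\Gamma^\alpha_{\mu\nu})$,
where $\hat\Gamma$ and $\Gamma$ are the Christoffel symbols of $\hat g$ and
$g$. The reduced equations in wave map gauge are
\[
\Ric[\hat g]-\tfrac12\mathrm{Lie}_\Xi\,\hat g=S[\hat\phi],\qquad
\Box_{\hat g}\hat\phi+\Xi\hat\phi=0 .
\]
In terms of the connection $\nabla^g$ of $g$ they read
\begin{equation}\label{red}
\begin{aligned}
\hat g^{\mu\nu}\nabla^g_\mu\nabla^g_\nu h&=2E-2(S[\phi+\zeta]-S[\phi])
+\mathrm{Riem}[g]*h+\nabla^gh*\nabla^gh,\\
\hat g^{\mu\nu}\nabla^g_\mu\nabla^g_\nu\zeta&=-\Box_g\phi
-(\hat g^{\mu\nu}-g^{\mu\nu})\nabla^g_\mu\nabla^g_\nu\phi .
\end{aligned}
\end{equation}
Here $*$ denotes sums of contractions with coefficients smooth in $g$ and $h$.
We multiply the inhomogeneous terms $E$ and $\Box_g\phi$ by a fixed spatial
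cut-off function that equals $1$ on $B_{L/4}$ and is supported in $B_{L/2}$. We
solve the resulting quasilinear system with zero Cauchy data at $t=0$. As long
as $h$ is small and $|t|\le T$, the solution is supported in $B_{5L/8}$ by
finite speed of propagation.

Let $\lambda=\eps R$. Divide all coordinates by $\lambda$ and multiply the
metrics by $\lambda^{-2}$. This preserves the equations and the values of the
metric components. In the new coordinates the time interval is
$|t|\le T/\lambda$, and Proposition \ref{approx} (i) becomes
\[
\pa^kg=O(\eps^{2+k})\quad(k\ge1),\qquad\pa^k\phi=O(\eps^2)\quad(k\ge0).
\]
Put $\gamma=\eps^{4/3}$, so that $\eps^2=\gamma^{3/2}$. Then (\ref{red}) has
the form
\begin{align*}
\hat g^{\mu\nu}\pa_\mu\pa_\nu h&=O(\gamma^{3/2})\pa h+O(\gamma^3)h
+O(\gamma^{3/2})\pa\zeta+N_1+r_1,\\
\hat g^{\mu\nu}\pa_\mu\pa_\nu\zeta&=O(\gamma^{3/2})\pa\zeta
+O(\gamma^{3/2})h+N_2+r_2 .
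\end{align*}
All derivatives of the coefficients obey the same bounds as the coefficients.
The terms $N_i$ are smooth functions of $(h,\pa h,\pa\zeta)$ that vanish to
second order, with uniformly bounded derivatives on a neighbourhood of $0$. By
Proposition \ref{approx} (ii), the inhomogeneous terms satisfy
\[
\|r_i(t)\|_{H^4(\R^3)}\le\exp(-c\,\eps^{1/4}/R)
\]
for some $c>0$, since powers of $\lambda$ can be absorbed by decreasing $c$.
Define
\[
\cN(t)=\|\pa h\|_{H^4}+\gamma\|h\|_{H^4}
+\gamma^{1/2}\big(\|\pa\zeta\|_{H^4}+\gamma\|\zeta\|_{H^4}\big),
\]
where $\pa$ includes the time derivative.

Suppose that $\cN\le\gamma^3$ on $[0,t]$. We apply the standard energy
estimates (\cite{Hor}, Sec.\ 6.3--6.4) to both equations, multiplying the
second by $\gamma^{1/2}$. The two coupling terms contribute
\[
C\gamma^{3/2}\|\pa\zeta\|_{H^4}+C\gamma^2\|h\|_{H^4}\le C\gamma\cN .
\]
The other linear terms, and the terms containing derivatives of $g$, are also
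bounded by $C\gamma\cN$. The quadratic terms, including commutators with $h$,
are bounded by $C\gamma^{-2}\cN^2\le C\gamma\cN$. Finally, the time derivatives
of the undifferentiated terms in $\cN$ are at most $\gamma\cN$. Hence
\[
\cN(t)\le C\int_0^t\big(\gamma\cN+\exp(-c\,\eps^{1/4}/R)\big)\,dt' .
\]
Since $\gamma/\lambda=\eps^{1/3}/R$, Gronwall's inequality gives
\[
\cN(t)\le\frac{CT}\lambda\exp\Big(\frac{CT\eps^{1/3}-c\,\eps^{1/4}}R\Big)
\qquad(0\le t\le T/\lambda).
\]
For small $\eps$ this is smaller than any power of $R$, and so it improves the
assumption $\cN\le\gamma^3$. The same argument applies for $t\le0$. By the
continuation criterion and persistence of regularity, the solution exists and
is smooth on the whole time interval. Sobolev's inequality gives the asserted
$C^1$ bounds in the original coordinates.

At $t=0$ we have $h=\pa h=0$ and $\zeta=\pa\zeta=0$. So $\Xi=0$ there, and
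$(\hat g,\hat\phi)$ satisfies the constraints by Proposition \ref{approx} (ii).
Over $B_{L/4}$ the reduced equations hold without modification. As usual
(\cite{CB}, Ch.\ VI), the constraints then imply $\pa_t\Xi=0$ at $t=0$, and the
Bianchi identity yields a linear homogeneous wave equation for $\Xi$. Thus
$\Xi=0$ in the domain of dependence of $\{0\}\times B_{L/4}$, which contains
$\Omega_4$. \ep

\begin{stm}{Theorem}\label{main}
\begin{itemize}
\item[(i)] On the domain $\Omega_4\subseteq\R^4$ there are smooth solutions
$(g_k,\phi_k)$ of (\ref{ES}) and an analytic Lorentzian metric $g_\infty$ such
that $(g_k,\phi_k)\to(g_\infty,0)$ uniformly and weakly in $H^1(\Omega_4)$.
\item[(ii)] For every $n\ge8$ there are a bounded domain
$\Omega\subseteq\R^n$, smooth Lorentzian metrics $g_k$ on $\Omega$ with
$\Ric[g_k]=0$, and an analytic Lorentzian metric $g_\infty$ such that
$g_k\to g_\infty$ uniformly and weakly in $H^1(\Omega)$.
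\end{itemize}
In both cases $\Ric[g_\infty]$ is the sum of two null dusts of positive
density, and $g_\infty$ does not solve the Einstein--massless Vlasov system on
any nonempty open subset of its domain.
\end{stm}
\pr (i) Take the solutions of Proposition \ref{exact} along the sequence from
Proposition \ref{approx} (iii). They are bounded in $H^1$ and converge
uniformly to $(g[u_0],0)$. Hence they also converge weakly in $H^1$. Now apply
Proposition \ref{limit}.

(ii) Let $g$ be a four-dimensional metric, let $b_1,\dots,b_4$ be real
functions on its domain, and put $b=\sum_ib_i$. By the formulae for warped
products and conformal changes, the Kaluza--Klein metric
\begin{equation}\label{KK}
e^{-b}g+\sum_{i=1}^4e^{2b_i}dw_i^2
\end{equation}
is Ricci-flat if and only if
\[
\Box_gb_i=0,\qquad
\Ric[g]=\sum_idb_i\otimes db_i+\tfrac12\,db\otimes db .
\]
The quadratic form $\sum_ib_i^2+\frac12b^2$ is positive definite. So there is a
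constant invertible matrix expressing the $b_i$ through the real and imaginary
parts of $\phi_\pm$ that turns these equations into (\ref{ES}).

We apply this to the solutions from (i) and add $n-8$ Euclidean directions. On
$\Omega=\Omega_4\times(0,1)^{n-4}$ we obtain smooth Ricci-flat metrics that are
bounded in $H^1$. Since $b_i\to0$ uniformly, they converge uniformly to the
product of $g[u_0]$ with a Euclidean metric. Proposition \ref{limit} completes
the proof. \ep

\begin{stm}{Remark}\rm
(i) Theorem \ref{main} does not contradict Burnett's conjecture in its original
form, which assumes bounded first derivatives. In the beams the first
derivatives of (\ref{KK}) are of order $\eps/R$. Their $L^p$ norms are bounded
for $p\le2$ and unbounded for every $p>2$.

(ii) The four additional dimensions serve to carry the two complex fields,
whose phases drop out of $S[\phi]$. This is what makes the stationary problem
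exactly two-dimensional. For gravitational waves in dimension four we know of
no such reduction, and our argument does not cover that case.
\end{stm}

\end{document}
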